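\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}

\title[Critical determinants and Hilbert's tenth problem]{Critical determinants of star bodies \\ and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

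\begin{abstract}
The basic problem of the geometry of numbers is to find the Hermite constant of a form $F$, or equivalently the critical determinant of the star body $|F|\leq 1$.
When $F$ has rational coefficients and the body is bounded, this constant is algebraic and can be computed.
We determine the values it takes when the body may be unbounded: they are exactly the nonnegative upper semicomputable real numbers.
We prove that no algorithm can distinguish the forms with constant $1$ from those with constant $2$.
We also reduce Hilbert's tenth problem over $\Q$ to deciding whether such a body has an admissible lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a real form of degree $d\geq 1$ in $n$ variables.
The minimum of $F$ on a lattice $\Lambda\subset\R^n$ and the Hermite constant of $F$ are defined by
\[
    m_F(\Lambda)=\inf_{x\in\Lambda\setminus\{0\}}|F(x)|,
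    \qquad
    \gamma(F)=\sup_{\det\Lambda=1}m_F(\Lambda).
\]
By Minkowski's theorem $\gamma(F)$ is finite.
The star body $|F|\leq 1$ is said to be of finite type if $\gamma(F)>0$, and its critical determinant is then $\gamma(F)^{-n/d}$.

The problem of evaluating $\gamma(F)$ goes back to Hermite \cite{hermite}, and the general theory is due to Mahler \cite{mahler}.
The form $xy$ gives the constant of Hurwitz's theorem on rational approximation.
Table~\ref{tab:known} lists this and other classical values; for details and references see \cite{cassels}.
Margulis's proof of the Oppenheim conjecture \cite{margulis} shows that $\gamma(F)=0$ for indefinite quadratic forms in five or more variables.
More recently, Kotsovolis \cite{kotsovolis} studied the whole set of values of $m_F$ for binary forms of higher degree.

\begin{table}[b]
    \centering
    \def\arraystretch{1.2}
    \begin{tabular}{l|c|l}
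        $F$ & $\gamma(F)$ & Found by \\
        \hline\hline
        $x^2+y^2$ & $2/\sqrt3$ & Lagrange \\
        $x^2+y^2+z^2$ & $2^{1/3}$ & Gauss \\
        $xy$ & $1/\sqrt5$ & Korkine and Zolotareff \\
        $x^2+y^2-z^2$ & $(2/3)^{1/3}$ & Markov \\
        $xyz$ & $1/7$ & Davenport \\
        $xy(x+y)$ & $1/\sqrt7$ & Mordell
    \end{tabular}
    \medskip
    \caption{Some classical Hermite constants.}
    \label{tab:known}
\end{table}

Suppose that $F$ is rational, meaning that its coefficients lie in $\Q$.
If $F$ has no real zero other than the origin, reduction theory leaves only finitely many lattice points to consider.
It then follows from Tarski's theorem \cite{tarski} that $\gamma(F)$ is an algebraic number which can be found in finitely many steps.
When the body is unbounded this argument breaks down, and each known value has required its own method.
Those values are nevertheless algebraic.
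This leaves two questions: is $\gamma(F)$ always algebraic, and is there a general procedure for finding it?

In this paper we answer both questions in the negative, and we describe exactly which numbers occur.
A real number $\gamma$ is called upper semicomputable if there is an algorithm that lists the rational numbers greater than $\gamma$.

\begin{theorem}\label{thm:values}
    There is an integer $n_0$ such that the following are equivalent for every real $\gamma\geq 0$.
    \begin{enumerate}
        \item We have $\gamma=\gamma(F)$ for some rational form $F$.
        \item We have $\gamma=\gamma(F)$ for some rational form $F$ in $n_0$ variables.
        \item The number $\gamma$ is upper semicomputable.
    \end{enumerate}
\end{theorem}

Thus $\pi$ and $\log 2$ are Hermite constants of rational forms.
So is $1-\sum 2^{-j}$, summed over those $j\geq 1$ for which the $j$-th Turing machine halts, and no algorithm produces the digits of this number.
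The statement of Theorem~\ref{thm:values} has the same shape as the description by Hochman and Meyerovitch \cite{HM} of the entropies of multidimensional shifts of finite type.

There is no general procedure even when the answer is known to be an integer.

\begin{theorem}\label{thm:undecidable}
    No algorithm can decide, given a rational form $F$ in $n_0$ variables with $\gamma(F)\in\{1,2\}$, whether $\gamma(F)=1$.
\end{theorem}

Since $\gamma(F^j)=\gamma(F)^j$, it follows that $\gamma(F)$ cannot be approximated to within any fixed factor.
Our last result concerns the weaker problem of recognizing the bodies of finite type.

\begin{theorem}\label{thm:finite-type}
    There is an algorithm which, given a polynomial $P$ over $\Z$ in any number of variables, produces a rational form $F$ such that $\gamma(F)=0$ if and only if $P$ has a rational zero.
\end{theorem}

It is easy to encode a Diophantine equation in the values of a form on one lattice.
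The difficulty is that $\gamma(F)$ involves all lattices, and a small deformation destroys the encoding.
We therefore use forms that are invariant under a large irreducible representation of $\SL_3$.
For these, the theorems of Ratner \cite{ratner} and of Mozes and Shah \cite{MS} leave only finitely many competing lattices up to symmetry.
This step follows the pattern of the isolation theorems for ternary quadratic forms \cite{CSD,margulis}; Yukie \cite{yukie} applied Ratner's theorem in a similar way to invariants of higher degree.
We then place a copy of the equation in each competing lattice.
The outer automorphism of $\SL_3$ allows a rational form to take a non-discrete set of values on such a lattice, and this is the source of the transcendental constants.
Our $n_0$ is large and the degrees of our forms are unbounded, so the results say nothing about forms in few variables.

Section~\ref{sec:upper} shows that $\gamma(F)$ is always upper semicomputable.
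In Section~\ref{sec:invariant} we study the lattices on which an invariant form can have a positive minimum, and in Section~\ref{sec:subspaces} we find subspaces of them on which invariants serve as coordinates.
Section~\ref{sec:construction} gives the construction and the proofs of Theorems~\ref{thm:values} and~\ref{thm:undecidable}.
Theorem~\ref{thm:finite-type} is proved in Section~\ref{sec:finite-type}.

From now on all lattices have determinant $1$.
Algebraic groups and varieties are identified with their sets of complex points, and $\sigma$ always denotes a field automorphism of $\CC$.
We often use the fact that a number fixed by every $\sigma$ is rational.

\section{Upper bounds for the Hermite constant}
\label{sec:upper}

One implication of Theorem~\ref{thm:values} is a simple compactness argument.

\begin{proposition}\label{prop:usc}
    If $F$ is a rational form then $\gamma(F)$ is upper semicomputable.
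\end{proposition}

\begin{proof}
Let $\mathcal M$ be the set of $g\in\SL_n(\R)$ for which the product of the lengths of the columns is at most $2^{n^2}$.
By Hermite's reduction theory every lattice is $g\Z^n$ for some $g\in\mathcal M$.
For a rational $r>0$ and an integer $j\geq1$, consider the statement
\begin{equation}\label{eq:truncated}
    \text{some $g\in\mathcal M$ satisfies $|F(gx)|\geq r-1/j$ for all $x\in\Z^n$ with $0<\|x\|\leq j$.}
\end{equation}
If $\gamma(F)\geq r$ then \eqref{eq:truncated} holds for every $j$.

Conversely, suppose that it holds for every $j$, with matrices $g_j$.
For large $j$ we have $|F|\geq r/2$ at each column of $g_j$, so the lengths of the columns are bounded below.
Since $g_j\in\mathcal M$, they are also bounded above.
Any limit point $g$ of the $g_j$ satisfies $m_F(g\Z^n)\geq r$.

Hence $r>\gamma(F)$ if and only if \eqref{eq:truncated} fails for some $j$.
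Each instance of \eqref{eq:truncated} is a first-order statement about the real field, so it is decidable by \cite{tarski}.
We can therefore list these $r$.
\end{proof}

\section{Geometry of numbers for invariant forms}
\label{sec:invariant}

Let $\fg=\mathfrak{sl}_3$ and $G=\Aut(\fg)$.
The identity component of $G$ is $H=\operatorname{PGL}_3$, of dimension $8$, and the other component contains $\theta:X\mapsto -X^t$.
Let $\sgn:G\to\{\pm1\}$ be the character with kernel $H$, so that
\begin{equation}\label{eq:cubic}
    \tr\big((hX)^3\big)=\sgn(h)\tr(X^3)\qquad(h\in G,\ X\in\fg).
\end{equation}
The group $H(\R)\cong\SL_3(\R)$ is connected and is generated by unipotent one-parameter subgroups.

Let $\mathcal F\subset\PP(\fg)$ be the variety of nilpotent matrices of rank one.
It is irreducible and spans $\PP(\fg)$, so $G$ acts faithfully on it.
For a large even integer $k$, let $V$ be the space of forms of degree $k$ on $\fg$, modulo those that vanish on $\mathcal F$.
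This is a representation of $G$ defined over $\Q$.
By the Borel--Weil theorem it is irreducible under $H$, its highest weight is $k$ times the highest root, and its dimension is
\[
    n=(k+1)^3.
\]
We fix a rational basis, identify $V(\R)$ with $\R^n$, and regard $G$ as a group of $n\times n$ matrices.
By Schur's lemma the normalizer of $H$ in $\operatorname{GL}(V)$ is $\CC^\times\times G$.

Since $V$ occurs only once among the forms of degree $k$, the Killing form induces a nondegenerate $G$-invariant rational quadratic form $T$ on $V$.
For every root $\alpha$, the multiples $\alpha,2\alpha,\dots,k\alpha$ are weights of $V$.
The corresponding weight spaces span a real totally isotropic subspace, so $T$ has Witt index at least $k$ over $\R$.

By an \emph{invariant} we mean a rational form $R$ on $V$ with $R\circ h=R$ for all $h\in G$.
If instead $R\circ h=\sgn(h)R$, we call $R$ an \emph{anti-invariant}.
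The ring generated by the invariants is finitely generated.
Hence there is an even integer $e$ such that every invariant of degree divisible by $e$ is a polynomial in those of degree $e$.
Let $I_0,\dots,I_M$ be a basis for the latter, and put
\[
    I=(I_0:\dots:I_M),\qquad \Phi=I_0^2+\dots+I_M^2.
\]
Then $I$ is the quotient map of geometric invariant theory, followed by an embedding of the quotient in $\PP^M$.
If $R$ is an invariant or anti-invariant of degree $j$, then $R^e$ is a form of degree $j$ in the $I_i$.
Thus there is a constant $C$ with
\begin{equation}\label{eq:dominate}
    |R(x)|\leq C\,\Phi(x)^{j/(2e)}\qquad(x\in\R^n).
\end{equation}
For this reason only lattices with $m_\Phi(\Lambda)>0$ will matter.

We say that a lattice $\Lambda=g\Z^n$ is \emph{arithmetic} if $g^{-1}Hg$ is defined over $\Q$.
This means that $\sigma(g)g^{-1}$ normalizes $H$ for every $\sigma$.
Equivalently, there are $\lambda_\sigma\in\CC^\times$ and $h_\sigma\in G$, necessarily unique, such that
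\begin{equation}\label{eq:galois}
    \sigma(x)=\lambda_\sigma h_\sigma x\qquad\text{for all }x\in\Q\Lambda.
\end{equation}
We call an arithmetic lattice \emph{special} if $\sgn(h_\sigma)=\sigma(\sqrt2)/\sqrt2$ for every $\sigma$.
Replacing $\Lambda$ by $h\Lambda$ with $h\in H(\R)$ replaces $h_\sigma$ by $\sigma(h)h_\sigma h^{-1}$, so both properties depend only on the orbit $H(\R)\Lambda$.

\begin{lemma}\label{lem:values}
    Let $\Lambda$ be arithmetic.
    Then $|T|$ has a least positive value $\tau=\tau(\Lambda)$ on $\Lambda$, and $\tau^n\in\Q$.
    If $R$ is an invariant of degree $2j$, then $\tau^{-j}R$ has rational coefficients with respect to a basis of $\Lambda$.
\end{lemma}

\begin{proof}
Choose $x_0\in\Lambda$ with $T(x_0)\neq0$.
By \eqref{eq:galois}, the number $R(x)/T(x_0)^j$ is fixed by every $\sigma$ when $x\in\Lambda$.
So $R/T(x_0)^j$ has rational coefficients with respect to a basis of $\Lambda$.
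Taking $R=T$ shows that $T(\Lambda)$ is discrete, and we may then choose $x_0$ with $|T(x_0)|=\tau$.
Finally, the rational quadratic form $\tau^{-1}T\circ g$ has determinant $\tau^{-n}\det T$.
\end{proof}

We need the following consequence of Dynkin's classification \cite{dynkin} (see also \cite{seitz}).
Suppose that $\mathfrak h\subsetneq\mathfrak l\subset\mathfrak{sl}(U)$ are complex Lie algebras, with $\mathfrak h$ simple and irreducible on $U$.
Then $\mathfrak l$ is $\mathfrak{sl}(U)$, $\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$, apart from an explicit list of exceptions in which $\mathfrak h\cong\mathfrak{sl}_3$ occurs for only finitely many $U$.
We always take $k$ large enough to avoid these.
Since the invariant bilinear form on $V$ is unique up to a scalar, the only Lie algebras between $\fg$ and $\mathfrak{sl}(V)$ are then $\fg$, $\mathfrak{so}(T)$ and $\mathfrak{sl}(V)$.

\begin{lemma}\label{lem:intermediate}
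    Let $L\subset\SL_n(\R)$ be a closed connected subgroup containing $H(\R)$.
    Suppose that the orbit $L\Lambda$ is relatively compact in the space of lattices and carries a finite $L$-invariant measure.
    Then $L=H(\R)$ and $\Lambda$ is arithmetic.
\end{lemma}

\begin{proof}
The group $L$ is $H(\R)$, the identity component of $\SO(T)(\R)$, or $\SL_n(\R)$.
The last is impossible because the space of lattices is not compact.
Write $\Lambda=g\Z^n$.
Since $L$ is simple and noncompact, Borel's density theorem \cite{borel} shows that $g^{-1}Lg\cap\SL_n(\Z)$ is Zariski dense in $g^{-1}Lg$.
In the first case this proves that $\Lambda$ is arithmetic.
In the second case it proves that $T\circ g$ is proportional to a rational form.
By Meyer's theorem $T$ then vanishes at some nonzero $x\in\Lambda$.
The orbit $Lx$ accumulates at the origin, which contradicts relative compactness.
\end{proof}

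\begin{proposition}\label{prop:finite}
    For each $c>0$, the set $\mathcal L_c$ of lattices with $m_\Phi(\Lambda)\geq c$ is a finite union of $H(\R)$-orbits of arithmetic lattices.
\end{proposition}

\begin{proof}
The set $\mathcal L_c$ is closed and $H(\R)$-invariant, and it is compact by Mahler's criterion.
Let $\Lambda\in\mathcal L_c$.
By Ratner's theorem \cite{ratner}, the closure of $H(\R)\Lambda$ is an orbit $L\Lambda$ with a finite invariant measure, where $L$ is closed and connected and contains $H(\R)$.
Lemma~\ref{lem:intermediate} shows that $\Lambda$ is arithmetic and that $H(\R)\Lambda$ is compact.

Suppose that $\mathcal L_c$ contains infinitely many distinct orbits, and let $\mu_i$ be their invariant probability measures.
By Moore's theorem each $\mu_i$ is ergodic for a unipotent one-parameter subgroup.
We may assume that $\mu_i$ converges to a probability measure $\mu$ on $\mathcal L_c$.
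Let $L'\supset H(\R)$ be the group of all elements of $\SL_n(\R)$ preserving $\mu$, and let $\Lambda\in\operatorname{supp}\mu$.
The theorem of Mozes and Shah \cite[Theorem~1.1]{MS} states that $\operatorname{supp}\mu=L'\Lambda$, and that there are $g_i\to1$ with
\[
    g_i\Lambda\in\operatorname{supp}\mu_i\subset g_iL'\Lambda\qquad\text{for all large }i.
\]
By Lemma~\ref{lem:intermediate} the identity component of $L'$ is $H(\R)$.
The inclusion shows that the connected group $g_i^{-1}H(\R)g_i$ is covered by countably many cosets of $L'$, so it equals $H(\R)$.
But $H(\R)$ is open in its normalizer in $\SL_n(\R)$.
Thus $g_i\in H(\R)$ and $\operatorname{supp}\mu_i=H(\R)\Lambda$ for all large $i$, a contradiction.
\end{proof}

It remains to see that there is a lattice of the kind we need.

\begin{proposition}\label{prop:special}
    There is a special lattice $\Lambda$ with $m_\Phi(\Lambda)>0$.
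\end{proposition}

\begin{proof}
The prime $7$ splits in $\Q(\sqrt2)$.
Let $\mathcal D$ be the central division algebra of degree $3$ over $\Q(\sqrt2)$ with local invariants $\frac13$ and $-\frac13$ at the two primes above $7$, and $0$ elsewhere.
Its corestriction to $\Q$ is trivial, so it has an involution $*$ with $\sqrt2^{\,*}=-\sqrt2$ by \cite[Theorem~3.1]{KMRT}.
Embed $\mathcal D$ in $\mathcal D\otimes_{\Q(\sqrt2)}\R\cong M_3(\R)$ and put
\[
    \fg'=\{X\in\mathcal D: X^*=-X,\ \tr X=0\}.
\]
Since $\fg'\oplus\sqrt2\,\fg'$ is the set of all elements of $\mathcal D$ of trace zero, $\fg'$ is a $\Q$-form of the Lie algebra $\fg(\R)$.
It contains no nonzero nilpotent matrix, and $\tr(X^3)\in\sqrt2\,\Q$ for all $X\in\fg'$.

The $\CC$-linear map $h_\sigma$ that agrees with $\sigma$ on $\fg'$ preserves brackets, so it lies in $G$.
By \eqref{eq:cubic} we have $\sgn(h_\sigma)=\sigma(\sqrt2)/\sqrt2$.
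Both $\sigma$ and $h_\sigma$ preserve $\mathcal F$, so $\mathcal F$ is also defined over $\Q$ with respect to $\fg'$.
Hence the forms of degree $k$ that take rational values on $\fg'$ give a $\Q$-form $V'$ of $V(\R)$.
For such a form $f$ we have $\sigma(f)=f\circ h_\sigma^{-1}=h_\sigma f$.
Take the $\Z$-span of a basis of $V'$ and rescale it to have determinant $1$.
The result $\Lambda$ satisfies \eqref{eq:galois} and is special.

By Lemma~\ref{lem:values} the set $\Phi(\Lambda)$ is discrete, so it is enough to show that $\Phi(x)\neq0$ for nonzero $x\in V'$.
If $\Phi(x)=0$ then the closure of $Hx$ contains the origin.
By Kempf's theorem \cite{kempf}, $x$ is then contracted to the origin by a one-parameter subgroup of $\Aut(\fg')$ defined over $\Q$.
A vector of nonzero weight for this subgroup in $\fg'$ is nilpotent, which is impossible.
\end{proof}

\section{Invariants as coordinates on a subspace}
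\label{sec:subspaces}

Call a point of $\PP(V)$ \emph{good} if it is stable and its stabilizer in $G$ is trivial.
We use two standard facts about a good point $[x]$.
First, the fiber of $I$ through $[x]$ is the orbit $G[x]$ \cite[Ch.~1]{GIT}.
Second, by Luna's slice theorem \cite{luna-slices}, the kernel of the differential of $I$ at $[x]$ is the tangent space to this orbit.

\begin{lemma}\label{lem:good}
    The points that are not good lie in a closed subset of $\PP(V)$ of codimension at least $k/2-8$.
\end{lemma}

\begin{proof}
By the Hilbert--Mumford criterion, a point that is not stable is $H$-conjugate to a point of one of finitely many subspaces.
Each of these is the sum of the weight spaces of nonnegative weight for a nontrivial one-parameter subgroup of the diagonal torus.
It omits the weights $\alpha,\dots,k\alpha$ for some root $\alpha$.
So the points that are not stable have codimension at least $k-8$.

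Now let $h\in G$ with $h\neq1$.
Since $h$ moves infinitely many points of $\mathcal F$, we can choose $X_1,\dots,X_{k/2}$ so that the $k$ points $[X_i]$ and $[hX_i]$ of $\mathcal F$ are distinct.
A form of degree $k$ can take arbitrary values at the $k$ vectors $X_i$ and $hX_i$.
On an eigenspace of $h$ in $V$, however, $f(hX_i)$ is determined by $f(X_i)$.
Thus every eigenspace has codimension at least $k/2$.
Letting $h$ vary in the $8$-dimensional group $G$ completes the proof.
\end{proof}

For the rest of this section we fix $m\geq2$ and assume that $k\geq2m+20$.
The next proposition is a general position argument of the kind used in Whitney's embedding theorem.

\begin{proposition}\label{prop:embed}
    Let $\Lambda_1,\dots,\Lambda_r$ be arithmetic lattices and put $\tau_j=\tau(\Lambda_j)$.
    There are injective linear maps $w_j:\CC^{m+1}\to V$ with the following properties.
    \begin{enumerate}
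        \item We have $w_j(\Z^{m+1})\subset\Lambda_j$ and $T(w_j(y_0,\dots,y_m))=\pm\tau_jy_0^2$.
        \item The point $[w_j(y)]$ is good for every $y\neq0$.
        \item The maps $\iota_j=I\circ w_j:\PP^m\to\PP^M$ are closed embeddings defined over $\Q$, and their images are disjoint.
    \end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $w_1,\dots,w_{j-1}$ have been chosen.
Take $x_0\in\Lambda_j$ with $|T(x_0)|=\tau_j$.
On the orthogonal complement of $x_0$ in $\Q\Lambda_j$, the form $T/\tau_j$ is rational and nondegenerate.
It has dimension $n-1$ and real Witt index at least $k-1$.
Applying Meyer's theorem $m$ times, we find independent $x_1,\dots,x_m\in\Lambda_j$ which are orthogonal to $x_0$ and span a totally isotropic subspace.
The map $w(y)=\sum y_ix_i$ satisfies (1).
Let $W$ be its image.

Property (1) also holds for $\omega w$ whenever $\omega\in\SO(T)$ preserves $\Lambda_j$.
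These $\omega$ form a subgroup of finite covolume in $\SO(T)(\R)$, so they are Zariski dense in $\SO(T)$ by \cite{borel}.
We impose two further conditions, each of which fails only for $\omega$ in a proper closed subset of $\SO(T)$.

Let $B\subset\PP(V)$ be the union of the set in Lemma~\ref{lem:good} and the closures of the sets $G\cdot\PP(w_i(\CC^{m+1}))$ for $i<j$.
It has codimension at least $m+2$.
The first condition is that $\PP(\omega W)$ does not meet $B$.
The $\SO(T)$-orbit of a nonzero vector $x$ has dimension $n-1$, while the cone over $B$ has dimension at most $n-m-2$.
So the $\omega$ with $[\omega x]\in B$ have codimension at least $m+1$.
This suffices, because $[x]\in\PP(W)$ depends on $m$ parameters.

Let $\Omega\subset V\times V$ be the set of pairs of the form $(x,\lambda hx)$ or $(x,\lambda x+Xx)$, where $\lambda\in\CC$, $h\in G$ and $X\in\fg$.
It has dimension at most $n+9$.
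The second condition is that $(\omega x,\omega x')\notin\Omega$ for all independent $x,x'\in W$.
The $\SO(T)$-orbit of an independent pair has dimension $\binom n2-\binom{n-2}2=2n-3$.
So each pair excludes a set of $\omega$ of codimension at least $n-12$.
This suffices, because the pair depends on $2m+2<n-12$ parameters.

Choose $\omega$ preserving $\Lambda_j$ and satisfying both conditions, and put $w_j=\omega w$.
The first condition gives (2) and the disjointness in (3).
The second shows that $\iota_j$ is injective and has injective differential, so it is a closed embedding.
It is defined over $\Q$ by Lemma~\ref{lem:values}.
\end{proof}

Let $\mathcal R^+$ be the ring of functions $R/T^l$, where $R$ is an invariant of degree $2l$ and $l\geq0$.
Define $\mathcal R^-$ in the same way using anti-invariants.
The functions in $\mathcal R^-$ have rational coefficients, but they can be irrational on a special lattice.

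\begin{lemma}\label{lem:coordinates}
    In Proposition~\ref{prop:embed}, suppose that $\Lambda_1,\dots,\Lambda_s$ are special.
    Then there are $\eta_1,\dots,\eta_m\in\mathcal R^+$ and $\rho\in\mathcal R^-$ such that
    \[
        \eta_i(w_j(1,y))=y_i\quad\text{and}\quad\rho(w_j(1,y))=\sqrt2
    \]
    for all $j\leq s$ and all $y=(y_1,\dots,y_m)\in\CC^m$.
\end{lemma}

\begin{proof}
The invariant $T^{e/2}$ is a rational linear combination of the $I_i$, so it defines a hyperplane in $\PP^M$.
Its inverse image under $\iota_j$ is the set $y_0=0$.
Hence $\iota_1,\dots,\iota_s$ give a closed embedding over $\Q$ of $s$ disjoint copies of affine $m$-space into the complement of this hyperplane.
It follows that the restriction map $\mathcal R^+\to\Q[y]^s$ is surjective.
This gives the $\eta_i$.

If $a\in\mathcal R^-$ and $y\in\Q^m$, then $a(w_j(1,y))/\sqrt2$ is fixed by every $\sigma$, by \eqref{eq:galois} and the definition of a special lattice.
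So the restrictions of the functions $a/\sqrt2$ form an ideal in $\Q[y]^s$.
We must show that it contains $1$.
By the Nullstellensatz it is enough to find, for each good point $[x]$, an anti-invariant of even degree that is nonzero at $x$.

The points $[x]$ and $[\theta x]$ are stable.
They lie in different $H$-orbits because $[x]$ has trivial stabilizer in $G$.
Thus there is an $H$-invariant complex form $R$ with $R(x)\neq0$ and $R(\theta x)=0$.
The form $R^2-R^2\circ\theta$ is nonzero at $x$, and it is a complex linear combination of anti-invariants of even degree.
\end{proof}

\section{The form attached to a listable set}
\label{sec:construction}

In this section we prove Theorems~\ref{thm:values} and~\ref{thm:undecidable}.
A set $E\subset\Z^2$ is listable if some program prints exactly its elements.
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{matiyasevich}, there is an absolute constant $\nu$ with the following property.
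From a program listing $E$ one can compute a polynomial $P\in\Z[y_1,\dots,y_\nu]$ whose integer zeros project onto $E$ under $y\mapsto(y_1,y_2)$.
We put $m=2\nu+6$, fix an even $k\geq2m+20$ that is large enough for Section~\ref{sec:invariant}, and let $n_0=n=(k+1)^3$.

We need a version of the equation $P=0$ that has no rational solutions at infinity and tolerates bounded denominators.
The use of a Pell equation for the first purpose is a device of R.~M.~Robinson (see \cite{smorynski}).

\begin{lemma}\label{lem:variety}
    Given a program listing $E$ and an integer $D\geq1$, one can compute rational equations for a closed set $Y\subset\PP^m$ with the following properties.
    \begin{enumerate}
        \item No rational point of $Y$ has $y_0=0$.
        \item If $(1:y)\in Y$ and $Dy\in\Z^m$, then $(y_1,y_2)\in E$.
        \item Every element of $E$ equals $(y_1,y_2)$ for some $y\in\Z^m$ with $(1:y)\in Y$.
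    \end{enumerate}
\end{lemma}

\begin{proof}
Choose $q$ with $2^q>D$.
Name the $m$ affine coordinates $y_1,\dots,y_\nu$, $z_1,\dots,z_\nu$, $t_1,\dots,t_4$, $a,a'$.
Define $Y$ by homogenizing each of the equations
\begin{equation}\label{eq:system}
    P(y_1,\dots,y_\nu)=0,\qquad z_i=y_i^q,\qquad a^2-2a'^2=1,\qquad a=\sum y_i^2+\sum z_i^2+\sum t_i^2.
\end{equation}
At a rational solution with $y_0=0$, the third equation gives $a=a'=0$, and the fourth shows that all other coordinates vanish.
This proves (1).
If $y_i$ is rational and $Dy_i^q\in\Z$ then $y_i\in\Z$, which proves (2).
Part (3) holds because the Pell equation has arbitrarily large solutions and every nonnegative integer is a sum of four squares.
\end{proof}

Both theorems will follow from the next proposition.

\begin{proposition}\label{prop:main}
    Let $E\subset\Z^2$ be a listable set that contains $(1,0)$ and is preserved by $(u,v)\mapsto(u,-v)$.
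    From a program listing $E$ one can compute a rational form $F$ in $n_0$ variables with
    \[
        \gamma(F)=\gamma_E:=1+\inf_{(u,v)\in E}(u-v\sqrt2)^2.
    \]
\end{proposition}

\begin{proof}
We begin by making some choices that do not depend on $E$.
By \eqref{eq:dominate} there is $\kappa_0>0$ with $\kappa_0T^e\leq\Phi$ on $\R^n$.
Let $\Lambda^*$ be the lattice of Proposition~\ref{prop:special}.
By Proposition~\ref{prop:finite} there is an open interval $J$ of positive numbers, all smaller than both $m_\Phi(\Lambda^*)$ and $\kappa_0\tau(\Lambda^*)^e$, which contains no value of $m_\Phi$.
The set $\mathcal L_c$ is the same for all $c\in J$, and it contains $\Lambda^*$.

Let $\Lambda_1,\dots,\Lambda_r$ represent its $H(\R)$-orbits.
Number them so that the special ones are $\Lambda_1,\dots,\Lambda_s$ and so that $\tau_1\geq\tau_j$ for all $j\leq s$.
Choose $c\in J$ for which $\kappa=c/\tau_1^e$ is rational, and put
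\[
    S=\kappa T^e.
\]
Since $\tau_1\geq\tau(\Lambda^*)$ we have $\kappa\leq\kappa_0$, so $0\leq S\leq\Phi$ on $\R^n$.
The least positive value of $S$ on $\Lambda_1$ is $c$, and $c^n\in\Q$ by Lemma~\ref{lem:values}.
As $J$ is open, there is a rational $\ep\in(0,1)$ with
\begin{equation}\label{eq:gap}
    m_\Phi(\Lambda_1)\geq(1+\ep)c,\qquad m_\Phi(\Lambda)<(1-\ep)c\quad\text{for all }\Lambda\notin\mathcal L_c.
\end{equation}

Take $w_j$, $\iota_j$, $\eta_i$ and $\rho$ from Proposition~\ref{prop:embed} and Lemma~\ref{lem:coordinates}.
Put $\psi=\eta_1-\rho\eta_2$, choose $l\geq1$ so that $S^l\psi$ is a polynomial, and define
\[
    \Psi=S^{2l}(1+\psi^2).
\]
This is an $H$-invariant rational form.
By \eqref{eq:dominate} we have $0\leq\Psi\leq C_0\Phi^{2l}$ for some integer $C_0$.
By Lemma~\ref{lem:values} there is $\delta>0$ such that $I_i(\Lambda_1)\subset\delta\Z$ for all $i$.
On the set of $x\in\Lambda_1$ with $0<S(x)<2c$, the form $T/\tau_1$ takes finitely many values, all rational.
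So the same lemma gives an integer $D\geq1$ such that
\begin{equation}\label{eq:denominator}
    D\eta_i(x)\in\Z\qquad\text{for all $i$ and all $x\in\Lambda_1$ with $0<S(x)<2c$.}
\end{equation}

Now let $E$ be given, and let $Y$ be as in Lemma~\ref{lem:variety} for this $D$.
Put
\[
    Z=\bigcup_{j\leq s}\iota_j(Y)\ \cup\ \{\iota_j(0:1:0:\dots:0): s<j\leq r\}.
\]
By elimination we compute integral forms of a common degree $b$ whose zero set in $\PP^M$ is $Z$.
Let $Q$ be the sum of their squares, evaluated at $(I_0,\dots,I_M)$.
For real $x$ with $\Phi(x)\neq0$ we have $Q(x)=0$ if and only if $I(x)\in Z$.
Moreover $Q(\Lambda_1)\subset\delta^{2b}\Z$, and we can compute an integer $C_1$ with $0\leq Q\leq C_1\Phi^b$.
Choose a multiple $N$ of $n$, larger than $2l$ and $b$, such that
\begin{equation}\label{eq:N}
    (C_0+C_1)(1-\ep)^N\leq1\qquad\text{and}\qquad(\delta^2/c)^b(1+\ep)^{N-b}\geq2.
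\end{equation}
Our form is
\[
    F=c^{-N}\big(\Psi S^{N-2l}+Q\,\Phi^{N-b}\big).
\]
It is a nonnegative $H$-invariant rational form of degree $2eN$.
Apart from the program for $E$, its computation uses only the $\iota_j$, the $I_i$, $S$, $\Psi$, the numbers $s$, $c^n$, $D$, $l$, $C_0$, $\ep$, and a positive rational lower bound for $\delta^2/c$.
This is a fixed finite list of rational data, which we build into the algorithm.

Note that $1\leq\gamma_E\leq2$.
We show first that $m_F(\Lambda)\leq\gamma_E$ for every lattice $\Lambda$.
If $\Lambda\notin\mathcal L_c$, then $m_F(\Lambda)\leq1$ by \eqref{eq:gap}, \eqref{eq:N} and the inequality $F\leq(C_0+C_1)(\Phi/c)^N$.
Otherwise we may assume that $\Lambda=\Lambda_j$.
If $j>s$, then $S$ and $Q$ both vanish at $w_j(0,1,0,\dots,0)$, so $m_F(\Lambda_j)=0$.
If $j\leq s$, let $(u,v)\in E$ and take $y$ from Lemma~\ref{lem:variety}(3).
The point $x=w_j(1,y)$ of $\Lambda_j$ satisfies $Q(x)=0$ and $S(x)=\kappa\tau_j^e\leq c$.
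Therefore
\[
    F(x)=(S(x)/c)^N\big(1+\psi(x)^2\big)\leq1+(u-v\sqrt2)^2,
\]
and so $m_F(\Lambda_j)\leq\gamma_E$.

It remains to show that $F(x)\geq\gamma_E$ for every nonzero $x\in\Lambda_1$.
If $Q(x)\neq0$ then $Q(x)\geq\delta^{2b}$, and $F(x)\geq2$ by \eqref{eq:gap} and \eqref{eq:N}.

Suppose that $Q(x)=0$.
Then $I(x)$ is a rational point of $Z$.
By Proposition~\ref{prop:embed}(3) it equals $\iota_j(p)$ for a unique $j$ and a unique rational point $p$ of $\PP^m$.
Let $x'\in\Q\Lambda_j$ be the image under $w_j$ of a rational vector representing $p$.
Since $[x']$ is good, we have $[x]=h[x']$ for some $h\in G$.
Let $h_\sigma$ and $h_\sigma'$ be the elements attached to $\Lambda_1$ and $\Lambda_j$ by \eqref{eq:galois}.
Applying $\sigma$ gives
\[
    h_\sigma h[x']=\sigma(h)h_\sigma'[x'].
\]
The stabilizer of $[x']$ is trivial, so $h_\sigma h=\sigma(h)h_\sigma'$ and hence $\sgn(h_\sigma')=\sgn(h_\sigma)$.
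Thus $\Lambda_j$ is special, which means that $j\leq s$ and $p\in Y$.

By Lemma~\ref{lem:variety}(1) we can write $p=(1:y)$.
Then $T(x)\neq0$, $\eta_i(x)=y_i$ and $\rho(x)=\sgn(h)\sqrt2$.
Consequently $S(x)\geq c$ and
\[
    F(x)=(S(x)/c)^N\big(1+(y_1-\sgn(h)y_2\sqrt2)^2\big).
\]
If $S(x)\geq2c$ this is at least $2$.
Otherwise $(y_1,y_2)\in E$ by \eqref{eq:denominator} and Lemma~\ref{lem:variety}(2).
The symmetry of $E$ then gives $F(x)\geq\gamma_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Clearly (2) implies (1), and (1) implies (3) by Proposition~\ref{prop:usc}.
Assume (3).
If $\gamma=0$, a nonzero linear form will do.
Otherwise write $\gamma=q\beta$ with $q\in\Q$ and $1\leq\beta<2$, and let
\[
    E=\big\{(u,v)\in\Z^2: 1+(|u|-|v|\sqrt2)^2>\beta\big\}.
\]
This set is listable because $\beta$ is upper semicomputable, and it satisfies the other hypotheses of Proposition~\ref{prop:main}.
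Since $|u-v\sqrt2|\geq\big||u|-|v|\sqrt2\big|$, we have $\gamma_E\geq\beta$.
Equality holds because the numbers $u-v\sqrt2$ with $u,v\geq0$ are dense in $\R$.
The form $F$ of the proposition therefore has $\gamma(qF)=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Given a Turing machine, consider the program that prints $(1,0)$, runs the machine, and prints $(0,0)$ if it halts.
Proposition~\ref{prop:main} turns this program into a form $F$ with $\gamma(F)=1$ if the machine halts and $\gamma(F)=2$ if it does not.
An algorithm separating these cases would solve the halting problem.
\end{proof}

\section{Proof of Theorem \ref{thm:finite-type}}
\label{sec:finite-type}

To force $\gamma(F)=0$ we must deal with all arithmetic lattices at once, so Proposition~\ref{prop:embed} is no longer enough.
We use instead one explicit subspace that has a conjugate in each of them.

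Let $m\geq1$ be arbitrary, and let $k\geq6m$ be even and large enough for Section~\ref{sec:invariant}.
For $X\in\fg$ put $p_j(X)=X_{11}^j+X_{22}^j+X_{33}^j$.
For $y\in\CC^{m+1}$ define
\[
    f_y=p_2^{k/2-3m}\sum_{i=0}^my_i\,p_2^{3i}\,p_3^{2(m-i)}\in V.
\]
Every nonzero triple with sum zero is the diagonal of a nilpotent matrix of rank one, so the linear map $y\mapsto f_y$ is injective.
Let $A\subset H$ be the diagonal torus and let $\mathcal N$ be its normalizer in $G$.
This group acts on the diagonal entries of $X$ by permutations and a common change of sign.
Hence $\mathcal N$ fixes every $f_y$.

\begin{lemma}\label{lem:torus}
    The map $y\mapsto I(f_y)$ is an injective morphism $\PP^m\to\PP^M$ defined over $\Q$.
    If $y\neq0$ is rational, then every arithmetic lattice contains a nonzero multiple of a vector in $Hf_y$.
\end{lemma}

\begin{proof}
A vector fixed by a maximal torus has a closed orbit \cite{luna-orbits}, so $I(f_y)$ is defined for $y\neq0$.
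Suppose that $I(f_y)=I(f_{y'})$.
Since invariants separate closed orbits, $f_{y'}=\lambda hf_y$ for some $\lambda\in\CC^\times$ and $h\in G$.
Both $A$ and $hAh^{-1}$ are maximal tori in the stabilizer of $f_{y'}$, so they are conjugate in that stabilizer.
We may therefore take $h\in\mathcal N$, and then $y'=\lambda y$.

Now let $\Lambda=g\Z^n$ be arithmetic.
The group $g^{-1}Hg$ has a maximal torus defined over $\Q$, which we write as $g^{-1}hAh^{-1}g$ with $h\in H$.
By \eqref{eq:galois} we have $\sigma(g)=\lambda_\sigma h_\sigma g$, so
\[
    \sigma(g^{-1}h)=\lambda_\sigma^{-1}g^{-1}h\,u_\sigma,\qquad\text{where }u_\sigma=h^{-1}h_\sigma^{-1}\sigma(h)\in G.
\]
As $\sigma$ preserves the chosen torus, $u_\sigma$ lies in $\mathcal N$.
For rational $y$ it follows that $\sigma(g^{-1}hf_y)=\lambda_\sigma^{-1}g^{-1}hf_y$.
So the projective point $[g^{-1}hf_y]$ is rational, and a nonzero multiple of $hf_y$ lies in $\Lambda$.
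\end{proof}

Let $P$ be the given polynomial, and define $Y\subset\PP^m$ by homogenizing \eqref{eq:system} with $q=1$.
Here $m$ depends on the number of variables of $P$.
As in Lemma~\ref{lem:variety}, the set $Y$ has no rational point at infinity.
Every nonnegative rational number is a sum of four rational squares, so $Y$ has a rational point if and only if $P$ has a rational zero.

Choose $k$ as above.
Generators for the ring of invariants can be computed \cite{DK}, and hence so can $e$ and the $I_i$.
By elimination we compute integral forms of a common degree $b$ that define the closed set
\[
    Z=\{I(f_y):y\in Y\}\subset\PP^M.
\]
Let $F$ be the sum of their squares, evaluated at $(I_0,\dots,I_M)$.
Then $0\leq F\leq C\Phi^b$ for some constant $C$.

Suppose that $Y$ has a rational point.
By Lemma~\ref{lem:torus}, every arithmetic lattice contains a nonzero vector at which $F$ vanishes.
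Every other lattice has $m_\Phi(\Lambda)=0$ by Proposition~\ref{prop:finite}, and hence $m_F(\Lambda)=0$.
Thus $\gamma(F)=0$.

Suppose instead that $Y$ has no rational point.
Then neither does $Z$, since the morphism in Lemma~\ref{lem:torus} is injective and defined over $\Q$.
Let $\Lambda$ be the lattice of Proposition~\ref{prop:special}.
For each nonzero $x\in\Lambda$ the point $I(x)$ is defined and rational, so $F(x)\neq0$.
The set $F(\Lambda)$ is discrete by Lemma~\ref{lem:values}, and therefore $\gamma(F)\geq m_F(\Lambda)>0$.
\qed

\begin{thebibliography}{99}

\bibitem{borel}
A.~Borel, \emph{Density properties for certain subgroups of semi-simple groups without compact components}, Ann. of Math. (2) \textbf{72} (1960), 179--188.

\bibitem{cassels}
J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{CSD}
J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955), 73--96.

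\bibitem{DK}
H.~Derksen and G.~Kemper, \emph{Computational invariant theory}, Springer, 2002.

\bibitem{dynkin}
E.~B. Dynkin, \emph{Maximal subgroups of the classical groups}, Amer. Math. Soc. Transl. (2) \textbf{6} (1957), 245--378.

\bibitem{hermite}
C.~Hermite, \emph{Extraits de lettres de M.~Ch.~Hermite \`a M.~Jacobi sur diff\'erents objets de la th\'eorie des nombres}, J. Reine Angew. Math. \textbf{40} (1850), 261--315.

\bibitem{HM}
M.~Hochman and T.~Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. (2) \textbf{171} (2010), 2011--2038.

\bibitem{kempf}
G.~R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. (2) \textbf{108} (1978), 299--316.

\bibitem{KMRT}
M.-A. Knus, A.~Merkurjev, M.~Rost, and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{kotsovolis}
G.~Kotsovolis, \emph{Bass note spectra of binary forms}, arXiv:2405.10252.

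\bibitem{luna-slices}
D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973), 81--105.

\bibitem{luna-orbits}
D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. \textbf{29} (1975), 231--238.

\bibitem{mahler}
K.~Mahler, \emph{On lattice points in $n$-dimensional star bodies. I. Existence theorems}, Proc. Roy. Soc. London Ser. A \textbf{187} (1946), 151--187.

\bibitem{margulis}
G.~A. Margulis, \emph{Formes quadratiques ind\'efinies et flots unipotents sur les espaces homog\`enes}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304} (1987), 249--253.

\bibitem{matiyasevich}
Yu.~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{MS}
S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 149--159.

\bibitem{GIT}
D.~Mumford, J.~Fogarty, and F.~Kirwan, \emph{Geometric invariant theory}, third ed., Springer, 1994.

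\bibitem{ratner}
M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{seitz}
G.~M. Seitz, \emph{The maximal subgroups of classical algebraic groups}, Mem. Amer. Math. Soc. \textbf{67} (1987), no.~365.

\bibitem{smorynski}
C.~Smory\'nski, \emph{Logical number theory I}, Springer, 1991.

\bibitem{tarski}
A.~Tarski, \emph{A decision method for elementary algebra and geometry}, second ed., University of California Press, 1951.

\bibitem{yukie}
A.~Yukie, \emph{Prehomogeneous vector spaces and ergodic theory. I}, Duke Math. J. \textbf{90} (1997), 123--147.

\end{thebibliography}

\end{document}
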